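\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
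\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On the \'etale site of a perfectoid ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tilting equivalence holds at the level of schemes: for any perfectoid ring $A$, Tate or integral, the small \'etale sites of $\Spec A$ and $\Spec A^\flat$ are equivalent. In particular, tilting gives a homeomorphism on the space of all prime ideals, closed or not, and corresponding residue fields have isomorphic absolute Galois groups.
\end{abstract}

\maketitle

A perfectoid Tate ring $A$ and its tilt $A^\flat$ have the same analytic geometry: their adic spectra are homeomorphic and have equivalent \'etale sites \cite{KL,Sch}. It is much less clear how their algebraic geometries compare. The rings are linked only by a multiplicative map $g \mapsto g^\sharp$, and the usual approximation arguments compare an element of $A$ with elements of $A^\flat$ only away from its zeros. One algebraic comparison occurs in Kedlaya's work on Banach fields \cite[Theorem~4.2]{Ked}, where the property of being a field is passed from $A$ to $A^\flat$. Dine \cite{Dine} later matched up certain closed prime ideals of the two rings, and so handled the property of being a domain. For integral perfectoid rings, \v{C}esnavi\v{c}ius and Scholze \cite{CS} compared the \'etale cohomology of the open subschemes which contain the whole generic fiber.

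We show that there is a complete comparison. For every perfectoid ring $A$, Tate or integral, \emph{the small \'etale sites of the schemes $\Spec A$ and $\Spec A^\flat$ are canonically equivalent} (Theorems~\ref{T:tate} and~\ref{T:integral}). Consequently, the rule $\frakp \mapsto \{g : g^\sharp \in \frakp\}$ defines a homeomorphism $\Spec A \cong \Spec A^\flat$ which preserves the absolute Galois groups of all residue fields (Corollary~\ref{C:points}). For a perfectoid field, this is the generalized Fontaine--Wintenberger theorem. For a perfectoid polydisc, it says for instance that the fraction fields of
\[
\CC_p\langle T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}\rangle
\qquad \text{and} \qquad
\CC_p^\flat\langle T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}\rangle
\]
have isomorphic absolute Galois groups, so that the first has $p$-cohomological dimension at most $1$ for every $n$.

The idea is to regard an \'etale $A$-algebra as the ring of functions of polynomial growth on its analytification (Proposition~\ref{P:gaga}). The analytification and the growth condition can both be tilted, and this produces an $A^\flat$-algebra. We show that it is \'etale whenever the original algebra is standard \'etale (Theorem~\ref{T:algebraize}). The proof needs a Nullstellensatz for functions of polynomial growth (\S\ref{sec:null}) and a finite set of such functions separating the points of every fiber (\S\ref{sec:sep}).

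\section{Perfectoid rings and spaces}

\begin{defn}
Let $p$ be a prime. By a \emph{perfectoid Tate ring} we mean a perfectoid ring in the sense of Fontaine, as in \cite[Definition~4.1]{Ked}; the zero ring is allowed. We write $A^\circ$ for the subring of power-bounded elements. The tilt $A^\flat = \varprojlim_{x \mapsto x^p} A$ is a perfectoid Tate ring of characteristic $p$. The projection $g \mapsto g^\sharp$ to $A$ is multiplicative, and on power-bounded elements it is additive modulo $p$.
\end{defn}

We need to pass between the two characteristics in both directions, so we adopt a symmetric setup.

\begin{hypothesis} \label{H:main}
Through \S\ref{sec:tilt}, let $A$ and $A'$ be perfectoid Tate rings whose tilts are identified. (The main cases are $A' = A^\flat$, $A = A'^\flat$, and $A' = A$.) Fix a topologically nilpotent unit $\varpi \in A^\flat$ such that $(\varpi^\sharp)^p$ divides $p$ in both $A^\circ$ and $A'^\circ$. For $a \in \ZZ[1/p]$, we write $\varpi^a$ also for $(\varpi^a)^\sharp$.

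Put $X = \Spa(A,A^\circ)$, and define $X^\flat$ and $X'$ likewise. The categories of perfectoid spaces over $X$, $X^\flat$, $X'$ are equivalent, compatibly with underlying topological spaces, affinoid perfectoid subspaces, and rational subsets \cite[\S 3]{ECD}. We denote corresponding objects by $Y$, $Y^\flat$, $Y'$. The word \emph{affinoid} always means affinoid perfectoid.
\end{hypothesis}

\begin{defn}
A \emph{geometric point} of a perfectoid space $Y$ over $X$ is a map $\Spa(K,K^\circ) \to Y$ with $K$ an algebraically closed nonarchimedean field. We identify the geometric points of $Y$, $Y^\flat$, $Y'$. For a geometric point $x$ of $X$, the \emph{geometric fiber} $Y_x$ is the set of lifts of $x$ to $Y$.

At each geometric point, let $v$ be the additive valuation with $v(\varpi) = 1$. Thus a function $f$ on $Y$, $Y^\flat$, or $Y'$ defines a function $v(f)$ on geometric points with values in $\RR \cup \{\infty\}$, and $v(g^\sharp) = v(g)$. Inequalities between such functions are to hold at every geometric point. On an affinoid, $\inf v(f)$ defines the topology of the ring of functions, and $f$ is power-bounded if and only if $v(f) \geq 0$. Finitely many functions $f_i$ on an affinoid with no common zero generate the unit ideal, so that $\min_i v(f_i)$ is bounded.
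\end{defn}

We use the following standard results. Like the other statements in this section, they apply equally over $X$, $X^\flat$, and $X'$.

\begin{lemma} \label{L:facts}
Let $V$ be an affinoid over $X$, put $S = \calO(V)$, and let $M$ be an integer.
\begin{enumerate}
\item[(a)] For $f \in S$, there exists $g \in S^\flat$ with $v(f - g^\sharp) \geq \min\{v(f),M\} + 1$.
\item[(b)] Let $\{V_i\}$ be a finite rational covering of $V$. If $f_i \in \calO(V_i)$ satisfy $v(f_i - f_j) \geq M$ on the overlaps, then there exists $f \in S$ with $v(f - f_i) \geq M-1$ on each $V_i$.
\item[(c)] Finite \'etale $S$-algebras are perfectoid, and tilting is an equivalence from these to finite \'etale $S^\flat$-algebras.
\item[(d)] A morphism of affinoids is an isomorphism if it is bijective on $(K,K^+)$-points for every algebraically closed nonarchimedean field $K$ and every open bounded valuation subring $K^+$.
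\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the approximation lemma \cite[Corollary~6.7]{Sch}, in the general form of \cite[Lemma~2.3.1]{CS}. Part (b) follows from the almost vanishing of $H^1(V,\calO^+)$ \cite[Theorem~3.24]{ECD}. For (c) and (d), see \cite[Theorem~6.1 and Lemma~5.4]{ECD}.
\end{proof}

\begin{lemma} \label{L:expand}
With $S$ as above, let $w \in S^\flat$ and let $S_1$ be the ring of functions on the rational subset $\{|w^\sharp| \leq 1\}$. Suppose that $f \in S_1$ satisfies $v(f) \geq c$ for some $c \in \RR$. Then for any $c_1 < c$, we can write
\[
f = \sum_{\alpha \in \ZZ[1/p]_{\geq 0}} f_\alpha (w^\alpha)^\sharp, \qquad f_\alpha \in S, \quad f_\alpha \to 0, \quad v(f_\alpha) \geq c_1.
\]
\end{lemma}
\begin{proof}
The map $S^\flat\langle T^{1/p^\infty}\rangle \to S_1^\flat$ taking $T$ to $w$ is surjective. By the open mapping theorem, the image of the power-bounded subring contains $\varpi^n S_1^{\flat\circ}$ for some $n$. Since Frobenius is bijective, this image contains $\varpi^\epsilon S_1^{\flat\circ}$ for all positive $\epsilon \in \ZZ[1/p]$. Let $I$ be the image of $S\langle T^{1/p^\infty}\rangle^\circ$ in $S_1^\circ$. Reduction modulo $\varpi$ shows that $\varpi^\epsilon S_1^\circ \subseteq I + \varpi S_1^\circ$. For $\epsilon < 1$, successive approximation gives $\varpi^\epsilon S_1^\circ \subseteq I$. The claim follows on rescaling $f$.
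\end{proof}

\begin{lemma} \label{L:roots}
For $P \in A^\circ[t]$ monic, the functor taking a perfectoid space $T$ over $X$ to the set of roots of $P$ in $\calO(T)$ is represented by an affinoid.
\end{lemma}
\begin{proof}
By \cite[Theorem~10.11]{BS}, the finite $A^\circ$-algebra $A^\circ[t]/(P)$ has a universal map to an integral perfectoid ring. The $\varpi$-adic completion $B$ of that ring is again perfectoid, and $B[1/\varpi]$ is a perfectoid Tate ring \cite[\S 2.1]{CS}, \cite[Lemma~3.21]{BMS}. For $\Spa(S,S^+)$ an affinoid over $X$, every root of $P$ in $S$ lies in $S^+$, which is a $\varpi$-adically complete integral perfectoid ring. Hence $B[1/\varpi]$, together with the integral closure of the image of $B$, represents the functor.
\end{proof}

\section{\'Etale algebras and tempered functions}

\begin{defn}
An $A$-algebra is \emph{standard} if it has the form $(A[t]/(P))[1/z]$, where $P \in A^\circ[t]$ is monic and $z \in \varpi \dot{P} A^\circ[t]$; here $\dot{P}$ is the derivative of $P$. Any standard \'etale algebra in the usual sense takes this form after rescaling. Hence every affine \'etale $A$-scheme is covered by finitely many principal open subschemes which are standard \cite[Tag~00UE]{Stacks}.

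For $U = \Spec C$ \'etale over $A$, let $U^{\an}$ be the perfectoid space over $X$ representing $T \mapsto \Hom_A(C,\calO(T))$. For $C$ standard, this is the locus $z \neq 0$ in the affinoid of Lemma~\ref{L:roots}; in general it is obtained by gluing. The formation of $U^{\an}$ commutes with fiber products and with base change in $A$.
\end{defn}

\begin{defn}
A \emph{gauge} of $U = \Spec C$ is a function on the geometric points of $U^{\an}$ of the form
\[
s_U = \max\{1, -v(c_1),\dots,-v(c_m)\},
\]
where $c_1,\dots,c_m$ generate $C$ as an $A$-algebra. Two positive functions are \emph{comparable} if their ratio is bounded above and below by positive constants. Any two gauges of $U$ are comparable, even if they are formed with different choices of $\varpi$.

A function $f$ on $U^{\an}$ or on $(U^{\an})'$ is \emph{tempered} if $v(f) \geq -N s_U$ for some constant $N$. We write $\calT(U^{\an})$ and $\calT((U^{\an})')$ for the rings of tempered functions. Every element of $C$ is tempered.
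\end{defn}

\begin{hypothesis} \label{H:standard}
Through \S\ref{sec:tilt}, let $Y$ be the analytification of a standard algebra $(A[t]/(P))[1/z]$ with $\deg P = d \geq 1$. The generators $t, 1/z$ define the gauge $s = v(z)$.

For each positive integer $\sigma$, let $Y_\sigma$ be the affinoid $\{|\varpi^\sigma| \leq |z|\}$; these exhaust $Y$. By Lemma~\ref{L:facts}(a), we may choose a unit $\zeta_\sigma$ on $Y_\sigma^\flat$ with $v(\zeta_\sigma^\sharp/z - 1) \geq 1$ on $Y_\sigma$. Then $|\zeta_\sigma| = |z|$ at every point, and in particular $v(\zeta_\sigma) = s$.
\end{hypothesis}

\begin{lemma} \label{L:pieces}
For each $\sigma$, the space $X$ is covered by $(d+1)^2$ rational subsets $V$ with the following property: for some integer $\tau \geq \sigma$, the map $Y_\tau \times_X V \to V$ is finite \'etale of constant degree at most $d$, and $t$ generates its coordinate ring over $\calO(V)$.
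\end{lemma}
\begin{proof}
Let $\sum_{i=0}^d a_i T^{d-i}$ be the characteristic polynomial of $z$ on $A[t]/(P)$, so that $a_0 = 1$. For $\tau \in \{\sigma,\sigma+4,\dots,\sigma+4d\}$ and $0 \leq k \leq d$, consider the rational subset
\[
V_{\tau,k} = \{ |a_i \varpi^{-i\tau}| \leq |a_k \varpi^{1-k\tau}| \neq 0 \text{ for all } i \neq k \}.
\]
At a geometric point of $X$, one of the $d+1$ values of $\tau$ has distance at least $2$ from the valuation of every root of the characteristic polynomial. Let $k$ be the number of roots of valuation less than $\tau$. The inequalities defining $V_{\tau,k}$ hold strictly at this point, and hence hold at its specializations. Thus the $V_{\tau,k}$ cover $X$.

Put $S = \calO(V_{\tau,k})$ and $w = z/\varpi^\tau \in S[t]/(P)$. Then $w$ is a root of a polynomial in $S^\circ[T]$ congruent to $T^{d-k}$ modulo $\varpi$. By Hensel's lemma, this polynomial is a product $Q_1 Q_2$ of comaximal factors with $Q_1 \equiv 1$, $Q_2 \equiv T^{d-k}$, and $Q_2$ monic. Hence $S[t]/(P) = S_1 \times S_2$, where $S_i = S[t]/(P,Q_i(w))$. We have $|w| > 1$ on the first factor and $|w| < 1$ on the second, so the first factor defines $Y_\tau \times_X V_{\tau,k}$. It is finite projective of rank $k$. It is \'etale because $w$, and therefore $\dot{P}$, is a unit in it.
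\end{proof}

\begin{lemma} \label{L:charpoly}
Suppose that $u \in \calO(Y')$ satisfies $v(u) \geq s$. Then there is a monic polynomial $\chi_u \in A'^\circ[T]$ of degree $d$ whose value at each geometric point $x$ of $X$ is
\begin{equation} \label{eq:charpoly}
T^{d - \#Y_x} \prod_{y \in Y_x} (T - u(y)).
\end{equation}
In particular, $x \mapsto \sum_{y \in Y_x} u(y)$ is given by an element $\Tr(u) \in A'$.
\end{lemma}
\begin{proof}
Fix $\sigma$, and let $V,\tau$ be as in Lemma~\ref{L:pieces}. Form the characteristic polynomial of $u$ for the finite \'etale map $Y'_\tau \times_{X'} V' \to V'$, and multiply it by a power of $T$ to make its degree $d$. Its coefficients differ from those of \eqref{eq:charpoly} by quantities of valuation at least $\sigma$, because $v(u) \geq 0$ everywhere and $v(u) \geq \sigma$ at the omitted points. By Lemma~\ref{L:facts}(b), each coefficient of \eqref{eq:charpoly} differs from some element of $A'$ by a quantity of valuation at least $\sigma - 1$ at every $x$. As $\sigma \to \infty$, these elements converge in $A'$.
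\end{proof}

\begin{prop} \label{P:gaga}
For every affine \'etale $A$-scheme $U = \Spec C$, the map $C \to \calT(U^{\an})$ is an isomorphism.
\end{prop}
\begin{proof}
By Zariski gluing, we may assume that $C$ is standard and $U^{\an} = Y$. Suppose that $Q \in A[t]/(P)$ vanishes on $Y$. At a geometric point of $X$ with field $K$, the image of $Q$ in the \'etale algebra $(K[t]/(P))[1/z]$ is zero, so $z^d Q = 0$ in $K[t]/(P)$. The coordinates of $z^d Q$ thus vanish everywhere on $X$, whence $z^d Q = 0$. This proves injectivity.

Let $h$ be tempered, and write $P(T)/(T-t) = \sum_i b_i T^i$ with $b_i \in A^\circ[t]/(P)$. Since $v(\dot{P}(t)) \leq s$, for $N$ large the functions $u_i = z^N h b_i/\dot{P}(t)$ satisfy $v(u_i) \geq s$. Apply Lemma~\ref{L:charpoly} with $A' = A$ and put $Q(T) = \sum_i \Tr(u_i) T^i \in A[T]$. By Lagrange interpolation on each geometric fiber, $Q(t) = z^N h$ on $Y$. Hence $h$ comes from $C$.
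\end{proof}

\section{A Nullstellensatz for tempered functions} \label{sec:null}

The space $Y'$ is not yet known to come from a scheme, so we must construct functions on it by analytic means.

\begin{lemma} \label{L:extend}
Let $\ell = bs + c$ with $b,c \in \ZZ[1/p]$, let $\eta > 0$, and suppose that $f \in \calO(Y'_\sigma)$ satisfies $v(f) \geq \ell$. Then there exists $F \in \calO(Y')$ such that
\[
v(F) \geq \ell - 1 - 2\eta s \ \text{ on } Y', \qquad
v(F - f) \geq \ell - 1 + \eta(\sigma - s) \ \text{ on } Y'_\sigma.
\]
\end{lemma}
\begin{proof}
Choose real numbers $\eta = \eta_0 < \eta_1 < \cdots < 2\eta$ and $0 = \epsilon_0 < \epsilon_1 < \cdots < 1$. Then choose integers $\sigma = \sigma_0 < \sigma_1 < \cdots$ such that $\kappa_n := (\eta_{n+1} - \eta_n)(\sigma_n - \sigma)$ tends to infinity. Starting from $F_0 = f$, we construct $F_n \in \calO(Y'_{\sigma_n})$ with
\begin{equation} \label{eq:induct}
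v(F_n) \geq \ell - \epsilon_n - \eta_n \max\{0, s - \sigma\}.
\end{equation}

Given $F_n$, put $\zeta = \zeta_{\sigma_{n+1}}$ and $w = \varpi^{\sigma_n}/\zeta$, and let $g$ be the unit $(\varpi^c \zeta^b)^\sharp$ on $Y'_{\sigma_{n+1}}$. Then $v(g) = \ell$ and $v(w) = \sigma_n - s$, and $Y'_{\sigma_n}$ is the subset $\{|w^\sharp| \leq 1\}$ of $Y'_{\sigma_{n+1}}$. By Lemma~\ref{L:expand},
\[
F_n = g \sum_\alpha f_\alpha (w^\alpha)^\sharp, \qquad f_\alpha \in \calO(Y'_{\sigma_{n+1}}), \quad v(f_\alpha) \geq -\epsilon_{n+1} - \eta_n(\sigma_n - \sigma).
\]
Define $F_{n+1}$ by retaining only the terms with $\alpha \leq \eta_{n+1}$. Since these exponents are bounded and $f_\alpha \to 0$, the new series converges on all of $Y'_{\sigma_{n+1}}$.

We have $\alpha v(w) \geq \eta_{n+1} v(w)$ for the discarded terms where $s \leq \sigma_n$, and for the retained terms where $s \geq \sigma_n$. Consequently, the function
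\begin{equation} \label{eq:step}
\ell - \epsilon_{n+1} + \eta_{n+1}(\sigma - s) + \kappa_n
\end{equation}
is a lower bound for $v(F_{n+1} - F_n)$ where $s \leq \sigma_n$, and for $v(F_{n+1})$ where $s \geq \sigma_n$. This gives \eqref{eq:induct} for $n+1$. Since $\kappa_n \to \infty$, the $F_n$ converge on every $Y'_\tau$. Their limit $F$ satisfies the first estimate by \eqref{eq:induct} and the second by \eqref{eq:step}.
\end{proof}

We next bound the coefficients in a B\'ezout identity on an affinoid. What matters is that the exponent depends only on the number of functions.

\begin{lemma} \label{L:bezout}
Let $S$ be the ring of functions on an affinoid over $X'$. Suppose that $f_1,\dots,f_m \in S^\circ$ and $\gamma \in S^\flat$ satisfy $v(\gamma) > \min_i v(f_i)$. Then $(\gamma^\sharp)^{2m(m+1)}$ belongs to the ideal $I = (f_1,\dots,f_m)$ of $S^\circ$.
\end{lemma}
\begin{proof}
The $f_i$ have no common zero, so $\varpi^e \in I$ for some integer $e \geq 0$. Apply Lemma~\ref{L:facts}(a) to $f_i$ with $M = e+1$ to obtain $g_i \in S^{\flat\circ}$. Then $\min_i v(g_i) = \min_i v(f_i)$.

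We first check that $(g_i^\sharp)^2 \in I$. The power-bounded function $(g_i^\sharp)^2/f_i$ on $\{|f_i| \geq |\varpi^M|\}$ and the zero function on $\{|f_i| \leq |\varpi^M|\}$ differ on the overlap by a function of valuation $M$. Lemma~\ref{L:facts}(b) therefore gives $b \in S^\circ$ with $v((g_i^\sharp)^2 - b f_i) \geq e$, and this suffices.

Put $R = S^{\flat\circ}$, $J = (g_1^2,\dots,g_m^2) \subseteq R$, and $\beta = \gamma^2$. We claim that $\beta$ is integral over $J$. By the valuative criterion \cite[\S 6.8]{HS}, we must show that $\beta \in JV$ for every homomorphism from $R$ to a valuation ring $V$. If $\varpi$ is a unit in $V$, this holds because $J$ contains a power of $\varpi$. If $\varpi$ is zero in $V$, it holds because $\beta$ is topologically nilpotent. Otherwise, localizing $V/\bigcap_n \varpi^n V$ at the radical of $(\varpi)$ yields a rank $1$ valuation ring, and hence a geometric point. At this point $v(\beta) > v(g_i^2)$ for some $i$, so $g_i^2$ divides $\beta$ in $V$.

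By integrality, there exists $k$ with $\beta^{k+n} \in J^n$ for all $n$. For $q \geq k$ a power of $p$, we get
\[
\beta^{(m+1)q} \in J^{mq} \subseteq (g_1^{2q},\dots,g_m^{2q}).
\]
Since $R$ is perfect, we can write $\beta^{m+1} = x_1 + \cdots + x_m$ with $x_i \in g_i^2 R$.

Finally, $(x_1 + \cdots + x_m)^\sharp$ is obtained by substituting $(x_i^\alpha)^\sharp$ for $T_i^\alpha$ in
\[
\Phi = \lim_{n \to \infty} (T_1^{1/p^n} + \cdots + T_m^{1/p^n})^{p^n} \in \ZZ_p\langle T_1^{1/p^\infty},\dots,T_m^{1/p^\infty}\rangle.
\]
Every monomial of $\Phi^m$ has total degree $m$, and so is divisible by some $T_i$. Hence $(\beta^\sharp)^{m(m+1)} \in (x_1^\sharp,\dots,x_m^\sharp) \subseteq I$.
\end{proof}

\begin{prop} \label{P:null}
Suppose that $f_1,\dots,f_m \in \calT(Y')$ satisfy $\min_i v(f_i) \leq Ns$ for some $N$. Then they generate the unit ideal of $\calT(Y')$.
\end{prop}
\begin{proof}
We may assume that $N$ is a positive integer and that $v(f_i) \geq -Ns$ for all $i$. On $Y'_\sigma$, apply Lemma~\ref{L:bezout} to the functions $(\zeta_\sigma^N)^\sharp f_i$ and $\gamma = \zeta_\sigma^{2N+1}$. This gives
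\[
1 = \sum_i b_{\sigma,i} f_i, \qquad b_{\sigma,i} \in \calO(Y'_\sigma), \quad v(b_{\sigma,i}) \geq -N_1 s,
\]
for a positive integer $N_1$ independent of $\sigma$. Apply Lemma~\ref{L:extend} with $\eta = 1$ to $b_{\sigma,i}$. We obtain $B_{\sigma,i} \in \calO(Y')$ with $v(B_{\sigma,i}) \geq -(N_1+3)s$. The error $e_\sigma = 1 - \sum_i B_{\sigma,i} f_i$ satisfies
\[
v(e_\sigma) \geq \sigma - (N + N_1 + 4)s.
\]
Where $s \leq \sigma$ this follows from the second estimate of Lemma~\ref{L:extend}, and where $s \geq \sigma$ it follows from the bound on $B_{\sigma,i}$.

Put $B_{0,i} = 0$ and $e_0 = 1$. Since $e_\sigma \to 0$ on every $Y'_\tau$,
\[
1 = \sum_{\sigma \geq 0} (e_\sigma^2 - e_{\sigma+1}^2)
= \sum_i f_i \sum_{\sigma \geq 0} (B_{\sigma+1,i} - B_{\sigma,i})(e_\sigma + e_{\sigma+1}).
\]
The term of index $\sigma$ in the inner sum has valuation at least $\sigma - (N + 2N_1 + 7)s$, so that sum converges to a tempered function.
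\end{proof}

\begin{remark}
Lemma~\ref{L:bezout} is a form of the Brian\c{c}on--Skoda theorem, which has been proved for perfectoid rings by Ma, McDonald, R.G., and Schwede \cite{MMRS}. The use of Frobenius in our proof comes from Hochster and Huneke \cite{HH}. Proposition~\ref{P:null} is analogous to H\"ormander's theorem on holomorphic functions with growth conditions \cite{Hor}. The squaring device at the end of its proof is suggested by the known fact that the kernel of the map from a derived $\varpi$-complete ring to its classical completion has square zero.
\end{remark}

\begin{cor} \label{C:null}
Let $U = \Spec C$ be \'etale over $A$. Then $f_1,\dots,f_m \in C$ generate the unit ideal if and only if $\min_i v(f_i) \leq N s_U$ for some $N$.
\end{cor}
\begin{proof}
The condition is necessary because the coefficients in a B\'ezout identity are tempered. For sufficiency, we may assume that $C$ is standard, and apply Propositions~\ref{P:gaga} and~\ref{P:null} with $A' = A$.
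\end{proof}

\begin{cor} \label{C:covers}
A finite family of morphisms $U_i \to U$ of affine \'etale $A$-schemes is a covering if and only if the following holds for some $N$: every geometric point $y$ of $U^{\an}$ lifts to a geometric point $y_i$ of some $U_i^{\an}$ with $s_{U_i}(y_i) \leq N s_U(y)$.
\end{cor}
\begin{proof}
Write $U = \Spec C$. A gauge of $C[1/f]$ is $\max\{s_U, v(f)\}$, so the condition holds for finite coverings by principal open subschemes. Replacing each $U_i$ by such a covering therefore affects neither condition. We may thus assume that $U_i = \Spec (C[t]/(P_i))[1/z_i]$ with $P_i$ monic. Since $t$ is integral over $C$, the gauge $s_{U_i}$ is comparable to $\max\{s_U, v(z_i)\}$.

Let $T^{d_i} + \sum_{j \geq 1} a_{ij} T^{d_i - j}$ be the characteristic polynomial of $z_i$ on $C[t]/(P_i)$. A prime of $C$ lies outside the image of $U_i$ if and only if $z_i$ is nilpotent in the fiber, that is, if and only if it contains $a_{ij}$ for all $j$. Hence the family is a covering exactly when the $a_{ij}$ generate the unit ideal. On the other hand, the least value of $v(z_i)$ at a root of $P_i$ over $y$ is $\min_j v(a_{ij}(y))/j$. The lifting condition therefore says that $\min_{i,j} v(a_{ij})$ is bounded above by a multiple of $s_U$. We conclude by Corollary~\ref{C:null}.
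\end{proof}

\section{Separation of fibers} \label{sec:sep}

The function $t$ separates the points of each geometric fiber of $Y$. An approximation to $t$ from Lemma~\ref{L:facts}(a) need not do so, since two values of $t$ may be much closer to each other than to $0$. We get around this by first subtracting a weighted average.

\begin{lemma} \label{L:finite sep}
For each $k \geq 1$, there exists $n_k$ with the following property. Let $S$ be the ring of functions on an affinoid over $X$, and let $S_1$ be a finite \'etale $S$-algebra of degree $k$ generated by one element. Then there are $n_k$ elements of $S_1^\flat$ which together separate the points of every geometric fiber over $S$.
\end{lemma}
\begin{proof}
Let $\widetilde{S}$ be the finite \'etale $S$-algebra classifying orderings of the fibers. It is Galois with group $\frakS_k$, and $S_1$ is the ring of invariants of $\frakS_{k-1}$. By Lemma~\ref{L:facts}(c), the same holds after tilting.

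Fix $\pi \in \frakS_k$ with $\pi \neq 1$, and let $H$ be the cyclic group it generates. There exists $\theta_0 \in \widetilde{S}^\flat$ with $\sum_{h \in H} h\theta_0 = 1$. After extracting a $p$-power root, we have $v(\theta_0) \geq -1/p$. The $H$-trace of $(\varpi^{1/p}\theta_0)^\sharp$ is congruent to $\varpi^{1/p}$ modulo $\varpi$. Dividing by this trace, we obtain $\theta \in \widetilde{S}$ with
\[
\sum_{h \in H} h\theta = 1, \qquad v(\theta) \geq -\tfrac{1}{2}.
\]

Among the $k$ conjugates in $\widetilde{S}$ of the given generator of $S_1$, choose one, say $a$, whose index is moved by $\pi$. Then $a - \pi a$ is a unit. The function
\[
\mu = \min_{h \in H} v(a - ha) = \min_{h_1,h_2 \in H} v(h_1 a - h_2 a)
\]
is therefore bounded, and it is $H$-invariant. Put
\[
f = a - \sum_{h \in H} h(\theta a) = \sum_{h \in H} (h\theta)(a - ha).
\]
Then $v(f) \geq \mu - \frac{1}{2}$, and $f - hf = a - ha$ for $h \in H$. Lemma~\ref{L:facts}(a), with $M \geq \sup \mu$, gives $g \in \widetilde{S}^\flat$ with $v(f - g^\sharp) \geq \mu + \frac{1}{2}$. It follows that $\min_h v(g^\sharp - hg^\sharp) = \mu$, so $g$ is nonconstant on every $H$-orbit of geometric points. Thus for each geometric point $y$, some $H$-translate of $g$ takes different values at $y$ and $\pi y$.

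Collecting these translates for all $\pi$, we get $g_1,\dots,g_r \in \widetilde{S}^\flat$, with $r \leq (k!)^2$, which separate the points of every geometric fiber of $\widetilde{S}$ over $S$. The coefficients of
\[
\prod_{h \in \frakS_{k-1}} \Bigl( T_0 + \sum_{j=1}^r (hg_j) T_j \Bigr)
\]
lie in $S_1^\flat$, and their number is bounded in terms of $k$. By unique factorization, they separate the $\frakS_{k-1}$-orbits in each fiber.
\end{proof}

\begin{lemma} \label{L:affinoid sep}
There exists $n$, depending only on $d$, with the following property. For every $\sigma$, there are power-bounded functions $f_1,\dots,f_n$ on $Y'_\sigma$ such that
\[
\min_j v(f_j(y) - f_j(y_1)) < 1
\]
whenever $y, y_1$ are distinct points of a geometric fiber of $Y_\sigma$.
\end{lemma}
\begin{proof}
The diagonal of an \'etale algebra is cut out by an idempotent. Hence the complement $D$ of the diagonal in $Y_\sigma \times_X Y_\sigma$ is affinoid.

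Let $V$ be one of the rational subsets of Lemma~\ref{L:pieces}. By Lemma~\ref{L:finite sep} and restriction, there are at most $\max_{k \leq d} n_k$ functions on $W = (Y_\sigma \times_X V)^\flat$ which separate the points of its fibers. This says that their differences have no common zero on the affinoid $(D \times_X V)^\flat$, a property which survives small perturbations. Let $a \in A^\flat$ be the denominator in a presentation of $V^\flat$ as a rational subset. Then $\calO(Y_\sigma^\flat)[1/a]$ has dense image in $\calO(W)$. After perturbing our functions and multiplying them by a power of $a$, we may therefore assume that they extend to $Y_\sigma^\flat$.

Letting $V$ vary, we obtain $g_1,\dots,g_n \in \calO(Y_\sigma^\flat)$ separating the points of all fibers, with $n$ depending only on $d$. Scale them to be power-bounded. The function $\min_j v(g_j(y) - g_j(y_1))$ is bounded on $D$, so it becomes less than $1$ after we replace the $g_j$ by their $p^i$-th roots for $i$ large. Since $\sharp$ is additive modulo $\varpi$, the functions $f_j = g_j^\sharp$ on $Y'_\sigma$ have the desired property.
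\end{proof}

Because $n$ does not depend on $\sigma$, we can assemble these functions into finitely many global ones.

\begin{prop} \label{P:separate}
There exist $u_1,\dots,u_r \in \calO(Y')$ with $v(u_j) \geq s$ such that
\[
\min_j v(u_j(y)) \leq 4s(y), \qquad \min_j v(u_j(y) - u_j(y_1)) \leq 4s(y)
\]
for every geometric point $y$ of $Y$ and every $y_1 \neq y$ in the same geometric fiber.
\end{prop}
\begin{proof}
Put $q = p^3 \geq 8$. For $k \geq 0$, put
\[
\sigma_k = q^{2k+2}, \qquad \ell_k = (1 + q^{-k})s + q^k.
\]
Using $\zeta_{\sigma_k}$, choose a unit $g_k$ on $Y'_{\sigma_k}$ with $v(g_k) = \ell_k$. Let $f_{k,1},\dots,f_{k,n}$ be functions on $Y'_{\sigma_k}$ as in Lemma~\ref{L:affinoid sep}, and put $f_{k,0} = 1$. Apply Lemma~\ref{L:extend} to $g_k f_{k,j}$ with $\eta = q^{-k}/4$. The resulting function $F_{k,j} \in \calO(Y')$ satisfies
\[
v(F_{k,j}) \geq s + \tfrac{1}{2} q^{-k} s + q^k - 1.
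\]
For $e \in \{0,1\}$ and $0 \leq j \leq n$, the series
\[
u_{e,j} = \sum_{k \equiv e \ (\mathrm{mod}\ 2)} F_{k,j}
\]
therefore converges, and $v(u_{e,j}) \geq s$. We show that these $2(n+1)$ functions have the required properties.

On the region $\Sigma_k$ where $q^{2k-1} \leq s \leq 3q^{2k+1}$, we have the following estimates.
\begin{itemize}
\item By Lemma~\ref{L:extend}, $v(F_{k,j} - g_k f_{k,j}) - \ell_k \geq \frac{1}{4} q^{k+1}(q-3) - 1 \geq 1$.
\item For $i \geq k+2$, we have $v(F_{i,j}) - \ell_k \geq q^{k+2} - 1 - 3q^{k+1} - q^k \geq 1$.
\item For $0 \leq i \leq k-2$, we have $v(F_{i,j}) - \ell_k \geq (\frac{1}{2}q^2 - 1)q^{k-1} - q^k \geq 1$.
\end{itemize}
Hence for $e \equiv k \pmod{2}$,
\begin{equation} \label{eq:dominant}
v(u_{e,j} - g_k f_{k,j}) \geq \ell_k + 1 \qquad \text{on } \Sigma_k.
\end{equation}
In particular, on $\Sigma_k$ we have $v(u_{e,0}) = \ell_k$ and $u_{e,j}/u_{e,0} \equiv f_{k,j} \pmod{\varpi}$.

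Given $y$, choose $k \geq 0$ with $q^{2k-1} \leq s(y) \leq q^{2k+1}$. Let $e$ be the parity of $k$, and put $L = \ell_k(y)$. Since $q^k \leq s(y)$, we have $v(u_{e,0}(y)) = L \leq 3s(y)$. This proves the first inequality.

For the second, by symmetry we may assume that $s(y) \leq s(y_1)$. Since $L + 1 \leq 4s(y)$, it suffices to rule out the possibility that
\[
v(u_{e,j}(y) - u_{e,j}(y_1)) \geq L+1 \qquad (0 \leq j \leq n).
\]
In that case $s(y_1) \leq v(u_{e,0}(y_1)) = L \leq 3s(y)$, so $y_1$ also lies in $\Sigma_k$. Moreover, the values of $u_{e,j}/u_{e,0}$ at $y$ and $y_1$ are congruent modulo $\varpi$. By \eqref{eq:dominant}, so are the values of $f_{k,j}$ for all $j$, contrary to Lemma~\ref{L:affinoid sep}.
\end{proof}

\section{Tilting of \'etale schemes} \label{sec:tilt}

\begin{defn}
A \emph{matched pair} consists of an affine \'etale $A$-scheme $U$, an affine \'etale $A'$-scheme $U'$, and an isomorphism $(U^{\an})' \cong (U')^{\an}$ over $X'$ under which the gauges of $U$ and $U'$ are comparable.

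For example, if $g \in A^\flat$, then $A[1/g^\sharp]$ and $A'[1/g^\sharp]$ form a matched pair with common gauge $\max\{1,v(g)\}$. Finite \'etale algebras which correspond under Lemma~\ref{L:facts}(c) form a matched pair with bounded gauges.
\end{defn}

\begin{theorem} \label{T:algebraize}
The $A'$-algebra $C' = \calT(Y')$ is \'etale, and it forms a matched pair with the standard algebra defining $Y$.
\end{theorem}
\begin{proof}
Take $u_1,\dots,u_r$ as in Proposition~\ref{P:separate}. For $\lambda$ in $\Lambda = \{\varpi^i : 0 \leq i \leq d(r-1)\}$, use Lemma~\ref{L:charpoly} to define
\[
w_\lambda = \sum_{j=1}^r \lambda^{j-1} u_j, \qquad \chi_\lambda = \chi_{w_\lambda}, \qquad
\delta_\lambda = \varpi w_\lambda \dot{\chi}_\lambda(w_\lambda) \in C'.
\]
Then $v(\delta_\lambda) \geq s$. For $y \in Y_x$, we have
\begin{equation} \label{eq:delta}
\delta_\lambda(y) = \varpi\, w_\lambda(y)^{d + 1 - \#Y_x} \prod_{y_1 \in Y_x \setminus \{y\}} (w_\lambda(y) - w_\lambda(y_1)).
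\end{equation}

We first show that the $\delta_\lambda$ generate the unit ideal of $C'$. The Vandermonde matrix of any $r$ distinct elements of $\Lambda$ is invertible over $A'$. Choose $c \geq 0$ such that the entries of all the inverse matrices satisfy $v \geq -c$. Given $y \in Y_x$, consider the vector $(u_j(y))_j$ and the vectors $(u_j(y) - u_j(y_1))_j$ for $y_1 \in Y_x \setminus \{y\}$. There are at most $d$ of these vectors $\xi$, and each has a coordinate of valuation at most $4s(y)$. Hence for each $\xi$, at most $r-1$ elements of $\Lambda$ satisfy $v(\sum_j \lambda^{j-1}\xi_j) > 4s(y) + c$. Some $\lambda$ avoids all of these exceptions, and for it \eqref{eq:delta} gives $v(\delta_\lambda(y)) \leq 1 + d(4s(y) + c)$. Proposition~\ref{P:null} now applies.

We next compute $C'[1/\delta_\lambda]$. Consider the standard $A'$-algebra
\[
E = (A'[T]/(\chi_\lambda))[1/(\varpi T \dot{\chi}_\lambda)]
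\]
and its analytification $Z$. Sending $T$ to $w_\lambda$ defines a homomorphism $E \to C'[1/\delta_\lambda]$, and also a morphism $W \to Z$, where $W \subseteq Y'$ is the locus $\delta_\lambda \neq 0$. Over a geometric point $x$, the points of $Z$ are the nonzero simple roots of the polynomial \eqref{eq:charpoly} for $w_\lambda$. Thus $W \to Z$ is bijective on geometric fibers. By the functorial definition of analytification, the lifts to $Y'$, $W$, or $Z$ of a $(K,K^+)$-point of $X'$ are the same as those of the underlying $(K,K^\circ)$-point. Hence $W \to Z$ is bijective on $(K,K^+)$-points. Since $v(\delta_\lambda) \geq s$, the preimage of $Z_\sigma$ is a rational subset of $Y'_{\sigma+1}$. By Lemma~\ref{L:facts}(d), $W \to Z$ is an isomorphism.

Restriction now defines a map $C'[1/\delta_\lambda] \to \calO(Z)$. It is injective, because a function on $Y'$ vanishing on $W$ is killed by $\delta_\lambda$. The gauge of $Z$ is $v(\delta_\lambda) \geq s$, so the image consists of tempered functions, and by Proposition~\ref{P:gaga} (over $A'$) it lies in $E$. The composition $E \to C'[1/\delta_\lambda] \to E$ is the identity. Therefore $C'[1/\delta_\lambda] \cong E$.

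It follows that $C'$ is \'etale over $A'$. The tautological map $Y' \to (\Spec C')^{\an}$ is an isomorphism, since it is so over each locus $\delta_\lambda \neq 0$. Let $s'$ be a gauge of $C'$. The generators defining $s'$ are tempered for $s$, so $s'$ is bounded by a multiple of $s$. Conversely, $s \leq \min_\lambda v(\delta_\lambda) \leq N s'$ for some $N$ by Corollary~\ref{C:null}.
\end{proof}

\begin{lemma} \label{L:sites}
An equivalence between the \'etale topoi of two affine schemes restricts to an equivalence between their small \'etale sites.
\end{lemma}
\begin{proof}
Coverings are the jointly epimorphic families, so it suffices to recognize the representable sheaves within the topos. We claim that $\calF$ is representable if and only if it is a union of subsheaves $\calG$ for which the diagonal of $\calG \times \calG$ has a complement. The affine open subschemes of an \'etale scheme have this property. Conversely, every sheaf on the small \'etale site is represented by an algebraic space \'etale over the base, and its subsheaves are open subspaces. The condition on $\calG$ makes it separated, and a separated locally quasi-finite algebraic space over a scheme is a scheme \cite[Tag~03XX]{Stacks}.
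\end{proof}

\begin{theorem} \label{T:tate}
For every perfectoid Tate ring $A$, there is a canonical equivalence $U \mapsto U^\flat$ between the small \'etale sites of $\Spec A$ and $\Spec A^\flat$ with the following properties.
\begin{enumerate}
\item[(a)] It commutes with base change along continuous homomorphisms of perfectoid Tate rings.
\item[(b)] It extends the tilting equivalence for finite \'etale algebras, and it takes $\Spec A[1/g^\sharp]$ to $\Spec A^\flat[1/g]$ for $g \in A^\flat$.
\item[(c)] If $U$ is standard, then $U^\flat$ is the spectrum of the ring of tempered functions on $(U^{\an})^\flat$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $A' = A^\flat$. By Proposition~\ref{P:gaga}, morphisms $U_1 \to U_2$ of affine \'etale $A$-schemes correspond bijectively to morphisms $\phi: U_1^{\an} \to U_2^{\an}$ over $X$ such that $s_{U_2} \circ \phi$ is bounded by a multiple of $s_{U_1}$. The same holds over $A'$. The matched pairs thus form a category $\calC$ whose projections to affine \'etale $A$-schemes and to affine \'etale $A'$-schemes are both fully faithful.

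A gauge of a fiber product is given by the maximum of gauges of the factors. Hence $\calC$ has finite limits, and both projections preserve them. By Corollary~\ref{C:covers} and quasicompactness, a family in $\calC$ is a covering under one projection if and only if it is a covering under the other. So the two \'etale topologies induce the same topology on $\calC$.

By Theorem~\ref{T:algebraize}, every affine \'etale $A$-scheme is covered by objects coming from $\calC$. Since Hypothesis~\ref{H:main} is symmetric, the same is true over $A'$. The comparison lemma \cite[III, 4.1]{SGA4} now identifies both \'etale topoi with the topos of sheaves on $\calC$, and Lemma~\ref{L:sites} gives the equivalence of sites.

By construction, the two members of a matched pair correspond to each other, which gives (b) and (c). Analytifications and gauges are compatible with base change, so base change takes matched pairs to matched pairs, compatibly with composition. This gives (a).
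\end{proof}

\section{Integral perfectoid rings and residue fields}

\begin{defn}
By an \emph{integral perfectoid ring} we mean a perfectoid ring $R$ in the sense of \cite[Definition~3.5]{BMS}; it may have $p$-torsion. We recall some facts from \cite[\S 3]{BMS} and \cite[\S 2.1]{CS}. There exists $\pi \in R^\flat$ such that $\pi^\sharp$ is a unit multiple of $p$. The ring $R^\flat$ is $\pi$-adically complete, and $R^\flat/(\pi) \cong R/(p)$. The ring $R[1/p]$ is a perfectoid Tate ring with tilt $R^\flat[1/\pi]$. The $p$-adic completion of an \'etale $R$-algebra $E$ is perfectoid, and its tilt is the $\pi$-adic completion of an \'etale $R^\flat$-algebra lifting $E/(p)$.
\end{defn}

\begin{theorem} \label{T:integral}
For every integral perfectoid ring $R$, there is a canonical equivalence $U \mapsto U^\flat$ between the small \'etale sites of $\Spec R$ and $\Spec R^\flat$. Over $R[1/p]$ it is the equivalence of Theorem~\ref{T:tate}, and over $R/(p)$ it is induced by $R/(p) \cong R^\flat/(\pi)$.
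\end{theorem}
\begin{proof}
Let $j$ and $i$ be the inclusions of $\Spec R[1/p]$ and $\Spec R/(p)$ into $\Spec R$. The \'etale topos of $\Spec R$ is obtained by gluing the topoi of these two subschemes along the functor $i^* j_*$ \cite[IV, 9.5]{SGA4}. The same holds for $R^\flat$ with $\pi$ in place of $p$. By Theorem~\ref{T:tate} and Lemma~\ref{L:sites}, it suffices to identify the two gluing functors.

For an \'etale $R/(p)$-algebra $\overline{E}$, let $E^h$ and $\widehat{E}$ be the henselization and the completion along $p$ of an \'etale lift; both are functorial in $\overline{E}$. For $\calF$ a sheaf of sets on $\Spec R[1/p]$, the sheaf $i^* j_* \calF$ is associated to the presheaf $\overline{E} \mapsto H^0(\Spec E^h[1/p], \calF)$. We claim that
\[
H^0(\Spec E^h[1/p], \calF) \to H^0(\Spec \widehat{E}[1/p], \calF)
\]
is bijective. For torsion abelian sheaves, this is part of the Fujiwara--Gabber theorem, which holds for any henselian pair with finitely generated ideal \cite[Corollary~1.18(2)]{BM}. The general case follows because $\calF$ is the sheaf of grouplike sections of the coalgebra $\FF_2[\calF]$, compatibly with pullback.

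The same description applies over $R^\flat$, with $\widehat{E}^\flat[1/\pi]$ in place of $\widehat{E}[1/p]$. Let $\calF^\flat$ be the sheaf corresponding to $\calF$. Theorem~\ref{T:tate}(a), applied to $R[1/p] \to \widehat{E}[1/p]$, gives a bijection
\[
H^0(\Spec \widehat{E}[1/p], \calF) \cong H^0(\Spec \widehat{E}^\flat[1/\pi], \calF^\flat)
\]
which is natural in $\overline{E}$ and $\calF$. This identifies the gluing functors.
\end{proof}

\begin{cor} \label{C:points}
Let $A$ be a perfectoid Tate ring or an integral perfectoid ring.
\begin{enumerate}
\item[(a)] The rule $\frakp \mapsto \frakp^\flat = \{g \in A^\flat : g^\sharp \in \frakp\}$ defines a homeomorphism $\Spec A \to \Spec A^\flat$. In particular, $A$ and $A^\flat$ have the same Krull dimension.
\item[(b)] The residue fields at $\frakp$ and $\frakp^\flat$ have isomorphic absolute Galois groups. In particular, every residue field of $A$ has $p$-cohomological dimension at most $1$.
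\item[(c)] For every \'etale $A$-scheme $U$, for instance any open subscheme of $\Spec A$, the schemes $U$ and $U^\flat$ have equivalent categories of finite \'etale covers, and $H^*(U,\calF) \cong H^*(U^\flat,\calF^\flat)$ for every abelian \'etale sheaf $\calF$ on $U$.
\end{enumerate}
\end{cor}
\begin{proof}
The open subsets of a scheme are the subobjects of the final object of its \'etale topos, and they determine the underlying space because it is sober. We thus obtain a homeomorphism. In the Tate case, Theorem~\ref{T:tate}(b) shows that it is given by the stated formula. In the integral case, we check the formula separately over $A[1/p]$ and $A/(p)$. This proves (a).

The points of the \'etale topos lying over $\frakp$ are all isomorphic, and their automorphism group is the absolute Galois group of the residue field \cite[VIII, 7.9]{SGA4}. Its topology is defined by the stabilizers of elements of stalks. This proves (b), since a field of characteristic $p$ has $p$-cohomological dimension at most $1$. Part (c) follows by localizing the topoi at $U$ and $U^\flat$; the finite \'etale covers are the finite locally constant sheaves.
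\end{proof}

\begin{cor} \label{C:cd}
Let $A$ be a perfectoid Tate ring and let $C$ be a standard \'etale $A$-algebra, for instance $A[1/f]$ for any $f \in A$. Then $H^i(\Spec C,\calF) = 0$ for all $i > 1$ and all \'etale sheaves $\calF$ of $\FF_p$-modules.
\end{cor}
\begin{proof}
By Theorem~\ref{T:tate}(c), $(\Spec C)^\flat$ is an affine scheme of characteristic $p$. For such schemes, the vanishing follows from \cite[X, 5.1]{SGA4} by passage to the limit.
\end{proof}

\begin{remark}
The restriction of Corollary~\ref{C:points}(a) to the spectrally reduced primes of a perfectoid Tate ring is due to Dine \cite{Dine}. Dine and Ishizuka \cite{DI} treated the perfectoid primes of an integral perfectoid ring. All of these primes are closed. The full spectrum is very large even in basic cases: Garzella \cite{Gar} showed that the perfectoid Tate algebra in one variable has uncountable Krull dimension.

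For an integral perfectoid ring and an open subscheme $U$ containing its generic fiber, the comparison of cohomology with constant torsion coefficients is \cite[Theorem~2.2.7]{CS}, and the comparison of finite \'etale covers is due to Kundu \cite{Kun}. The case $C = A$ of Corollary~\ref{C:cd}, for $A$ a $\mathbb{Q}_p$-algebra, is a theorem of Bhatt and Scholze \cite[Theorem~11.1]{BS}. Our proof is not independent of their work, as it uses their perfectoidization theorem in Lemma~\ref{L:roots}.
\end{remark}

We have shown that standard \'etale schemes have affine tilts. Our argument does not settle the following refinement.

\begin{question}
Is $U^\flat$ affine for every affine \'etale scheme $U$ over a perfectoid ring?
\end{question}

\end{document}
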